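\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1.3in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rth}{\R^3}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ho}{\widehat{\omega}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill\ensuremath{\Box}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\qed\par\medskip}

\begin{document}
\title{The umbilics of properly embedded\\ constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
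\maketitle

\begin{abstract}
We prove that a connected, properly embedded surface of nonzero constant
mean curvature in $\rth$ without umbilics is a Delaunay unduloid or a
round cylinder. More generally, Hopf's count of umbilics holds for all
properly embedded surfaces of nonzero constant mean curvature other than
spheres. In particular, infinite topology forces infinitely many umbilics.
No bound on curvature, genus or area is assumed. These results come from
a local estimate which shows that, beyond a universal distance from its
umbilics, the surface consists of almost rotational tubes.

\vspace{.1cm}\noindent{\it Mathematics Subject Classification:}
Primary 53A10, Secondary 53C42, 35B50
\end{abstract}

\section{Introduction.}

The subject of this paper is the global structure of properly embedded
surfaces in $\rth$ whose mean curvature $H=\frac12(\lambda_1+\lambda_2)$ is a
positive constant. Here $\lambda_1\geq\lambda_2$ are the principal
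curvatures. A surface of constant mean curvature $H>0$ will be called a
$CMC$ surface. The complete, noncompact, embedded $CMC$ surfaces of
revolution are Delaunay's {\it unduloids}, among which we count the round
cylinder.

An {\it umbilic} is a point where $\lambda_1=\lambda_2$. Equivalently, the
Gaussian curvature $K$ equals $H^2$ there, so the umbilics are determined by
the metric and $H$. On a connected $CMC$ surface which does not lie in a
sphere, they are the isolated zeros of the holomorphic Hopf differential,
and we always count them with their orders. On a closed surface their
number is $-2\chi$; see~\cite{Hopf}.

There is no formal reason for this count to survive on a noncompact
surface. Every open Riemann surface carries a holomorphic quadratic
differential without zeros. Moreover, Scherk's periodic minimal surfaces
are properly embedded, have infinite genus, and have no umbilics. We prove
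that nothing of this kind happens when $H\neq0$. Below, $\B(R)$ is the open
ball of radius $R$ about the origin.

\begin{theorem}[Classification Theorem]\label{class}
A connected, properly embedded $CMC$ surface in $\rth$ without umbilics,
that is, with $K<H^2$ everywhere, is an unduloid.
\end{theorem}

\begin{theorem}[Umbilic Index Theorem]\label{index}
Let $M\subset\rth$ be a connected, noncompact, properly embedded $CMC$
surface.
\begin{enumerate}
\item $M$ has finitely many umbilics if and only if it has finite
topology. In that case the number of umbilics is $-2\chi(M)$.
\item There is a universal constant $c$ such that, if $M$ has at most $n$
umbilics in $\B(R+c(n+1)/H)$, then $M\cap\B(R)$ has genus at most $n/2$.
\end{enumerate}
\end{theorem}

The next theorem describes an arbitrary properly embedded $CMC$ surface
away from its umbilics.

\begin{theorem}[Tube Theorem]\label{tube}
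For every $\ve\in(0,\frac1{100}]$ there is a constant $R_\ve$ with the
following property. Let $M\subset\rth$ be a connected, properly embedded
$CMC$ surface, and let $G$ be the set of points of $M$ at distance greater
than $R_\ve/H$ in $\rth$ from the set of umbilics.
\begin{enumerate}
\item $G$ is contained in a disjoint union of open annuli in $M$. These
annuli contain no umbilics and are fibered by closed geodesics of the flat
metric defined by the Hopf differential.
\item Through each $x\in G$ passes an unduloid $D$ of mean curvature $H$
which approximates $M$ in the following sense. Let $r$ be the distance from
$x$ to the axis of $D$. There are a conformal covering map
$X_D\colon\R^2\to D$, whose first variable is the angle of rotation, and a
conformal immersion $X\colon\{|u|\leq1/\ve\}\to M$, such that
$X(0)=X_D(0)=x$ and $\|X-X_D\|_{C^2}\leq\ve r$.
\end{enumerate}
\end{theorem}

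For surfaces of finite topology, Theorem~\ref{class} and the formula in
Theorem~\ref{index} follow from the work of Meeks~\cite{Meeks} and of
Korevaar, Kusner and Solomon~\cite{KKS}. They proved that annular ends are
asymptotic to unduloids, and that a surface of finite topology with two
ends is an unduloid. See Korevaar and Kusner~\cite{KK} for the further
structure of these surfaces. Surfaces of infinite topology exist in great
variety~\cite{Lawson,Kap}, and much less is known about them. Meeks and
Tinaglia~\cite{MTdyn} found unduloids as limits of translates of such a
surface, provided that its curvature is bounded and its area or genus grows
less than quadratically. This is the main ingredient in their rigidity
theorem for $CMC$ surfaces~\cite{MTrig}, and they point out there that the
curvature bound ought to be unnecessary for rigidity in finite genus.
Theorem~\ref{tube} locates pieces of unduloids by an intrinsic condition,
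with no hypothesis on curvature, area or genus.

Theorem~\ref{class} is the counterpart for $H\neq0$ of the Negative
Curvature Conjecture of Meeks, P\'erez and Ros (see~\cite{MP}). That
conjecture asserts that a complete embedded minimal surface without
umbilics is a catenoid, a helicoid or a Scherk surface. We do not settle
the minimal case; see Remark~\ref{minimal}. Theorem~\ref{class} is also a
Euclidean version of the conjectures of Lawson and of Pinkall and Sterling,
proved by Brendle~\cite{Br1} and by Andrews and Li~\cite{AL}. Indeed, the
closed constant mean curvature surfaces in $\mathbb{S}^3$ without umbilics
are the tori, and these authors showed that the embedded ones are
rotational. For cylinders of finite type in $\mathbb{S}^3$, see Hauswirth,
Kilian and Schmidt~\cite{HKS}.

Our three theorems rest on one local estimate. For a point $p$ of an
embedded $CMC$ surface $\Sigma$, let $1/\mu(p)$ be the radius of the
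largest open ball which is tangent to $\Sigma$ at $p$ on the mean convex
side and is disjoint from $\Sigma$. Always $\mu\geq\lambda_1$.

\begin{theorem}[Pinching Estimate]\label{pinch}
Let $\Sigma$ be a connected $CMC$ surface without umbilics which is
properly embedded in an open ball $B$. If $p\in\Sigma$ and
$\dist(p,\partial B)\geq R\geq28/H$, then
$$\mu(p)-\lambda_1(p)\leq
7\,e^{-HR/12}\,\big(\lambda_1(p)-\lambda_2(p)\big).$$
\end{theorem}

The starting point of the proof is the two-point maximum principle of
Andrews~\cite{An}, in the refined form found by Brendle~\cite{Br1,Br2}.
The idea of comparing $\mu-H$ with $\lambda_1-H$ is due to Andrews and
Li~\cite{AL}. Recently Niu~\cite{Niu} used the inscribed radius in place of
curvature bounds to study properly embedded hypersurfaces of finite index.

The arguments of~\cite{Br1,AL} take place at a maximum of the ratio
$(\mu-H)/(\lambda_1-H)$ on a compact surface. In our setting both this ratio
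and the curvature could a priori grow arbitrarily fast. The new step is to
pass to Bonnet's parallel surface $x^*=x+N/H$. When $H=1$, we show that
$$V=\frac{(\mu-\lambda_1)^2}{(\lambda_1-1)^2\,\mu}
\qquad\text{satisfies}\qquad \Delta^*V\geq2V+2V^2,$$
where $\Delta^*$ is the Laplacian of the parallel surface. This is an
inequality of the type studied by Keller~\cite{Ke} and Osserman~\cite{Os},
and it gives interior bounds with no growth assumption.

\section{Background on the Hopf differential and on unduloids.}\label{sec2}

From now on we scale so that $H=1$. Let $g$ be the metric of a $CMC$
surface, with gradient $\nabla$ and Laplacian $\Delta$. Let $N$ be the unit
normal in the direction of the mean curvature vector and let $A=-dN$. Write
$$\lambda_1=1+a,\qquad\lambda_2=1-a,\qquad a\geq0,$$
and let $e_1,e_2$ be corresponding orthonormal principal directions. The
position vector and the normal satisfy $\Delta x=2N$ and
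$\Delta N=-|A|^2N$, where $|A|^2=2+2a^2$. Hence the parallel map $x^*=x+N$
satisfies
\begin{equation}\label{parallel}
dx^*(e_1)=-ae_1,\qquad dx^*(e_2)=ae_2,\qquad\Delta x^*=-2a^2N.
\end{equation}

The following facts express that the Hopf differential is
holomorphic~\cite{Hopf}. The metric $g_0=a\,g$ is flat where $a>0$, and it
has a cone point of angle $(m+2)\pi$ at an umbilic of order $m$. We call
$g_0$ the {\it flat metric} and write $\nabla^0$ for its gradient, measured
in $g_0$. Since $K=1-a^2$, flatness means that
\begin{equation}\label{simons}
\Delta\log a=2(1-a^2).
\end{equation}
The principal directions are parallel for $g_0$. So the flat exponential
map $X$ at a point with $a>0$, taken in the principal frame, is a
conformal curvature line parametrization wherever it is defined. Its metric
is $g=e^{2\omega}(du_1^2+du_2^2)$, where $a=e^{-2\omega}$.

On the set where $a>0$ we define two scales,
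$$\tau=\big(|\nabla^0\omega|^2+4\cosh^2\omega\big)^{-1/2},
\qquad\sigma=e^\omega\tau .$$
The first is a length for $g_0$, and the second is the corresponding length
for $g$. Directly from the definitions,
\begin{equation}\label{scales}
\sigma\leq\lambda_1\sigma\leq1,\qquad
\sigma|\nabla\omega|=\tau|\nabla^0\omega|\leq1 .
\end{equation}

Fix a point $x$ with $a(x)>0$, and let $\tau_0,\sigma_0,\omega_0$ be the
values of $\tau,\sigma,\omega$ at $x$. The {\it scaled chart} at $x$ is
$$\hX(u)=\frac{X(\tau_0u)-x}{\sigma_0},\qquad
\ho(u)=\omega(X(\tau_0u))-\omega_0 .$$
Put $\alpha=\tau_0e^{\omega_0}=\sigma_0$, $\beta=\tau_0e^{-\omega_0}$ and
$k_\pm=\alpha e^{\ho}\pm\beta e^{-\ho}$. With subscripts on $\ho$ denoting
derivatives, the structure equations are
\begin{equation}\label{system}
\begin{gathered}
\ho_{11}+\ho_{22}=-k_+k_-,\qquad\partial_i\hX=e^{\ho}e_i,\\
\partial_1e_1=-\ho_2e_2+k_+N,\qquad\partial_1e_2=\ho_2e_1,\qquad
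\partial_1N=-k_+e_1,\\
\partial_2e_1=\ho_1e_2,\qquad\partial_2e_2=-\ho_1e_1+k_-N,\qquad
\partial_2N=-k_-e_2 .
\end{gathered}
\end{equation}
The function $E=\ho_1^2+\ho_2^2+k_+^2$ equals $\tau_0^2/\tau^2$. In
particular $E(0)=1$, and so $\alpha+\beta\leq1$.

\begin{definition}{\rm A {\em model} is a solution of \eqref{system} on
$\R^2$, with constants $\alpha,\beta\geq0$, such that $\ho$ depends only on
$u_2$, $\ho(0)=0$, $\hX(0)=0$ and $E(0)=1$.}
\end{definition}

If $\ho$ depends only on $u_2$, then $E$ is a first integral of
$\ho''=-k_+k_-$. Thus $E\equiv1$ and $|\ho'|\leq1$, and every local solution
of this kind extends to a model. A model depends continuously on $\alpha$,
$\beta$, $\ho'(0)$ and the frame at the origin.

\begin{lemma}\label{model}
The map $\hX$ of a model is $2\pi$-periodic in $u_1$ and is injective on
$(\R/2\pi\Z)\times\R$. If $\alpha,\beta>0$, then its image is an unduloid of
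mean curvature $\alpha$, the angle of rotation is $u_1$, and the distance to
the axis is $e^{\ho}$.
\end{lemma}

\begin{proof}
The vectors $e_1$, $n=-\ho'e_2+k_+N$ and $\xi=k_+e_2+\ho'N$ are
orthonormal. By \eqref{system}, $\xi$ is constant, $e_1$ and $n$ do not
depend on $u_2$, and $\partial_1e_1=n$, $\partial_1n=-e_1$. The point
$z=\hX+e^{\ho}n$ satisfies $\partial_1z=0$ and
$\partial_2z=e^{\ho}k_+\xi$. So $\hX$ is a surface of revolution, whose
parallels have centers $z(u_2)$ and radii $e^{\ho(u_2)}$.

If $\alpha+\beta>0$, the centers move strictly monotonically. If
$\alpha=\beta=0$, then $\ho'=\pm1$ and the radii are strictly monotone. In
both cases $\hX$ is injective on the cylinder. If $\alpha,\beta>0$, then
$k_+\leq1$ shows that $\ho$ is bounded, so the surface is complete. Its mean
curvature is $\frac12e^{-\ho}(k_++k_-)=\alpha$.
\end{proof}

The models with $\alpha\beta=0$ are the catenoid, the twice punctured
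sphere and the punctured plane. They describe the different parts of an
unduloid with very small necks.

\section{Background on the inscribed radius.}\label{sec3}

Let $B$ be an open ball or all of $\rth$, and let $\Sigma$ be a connected
surface with $H=1$ and without umbilics, properly embedded in $B$. Then
$B-\Sigma$ has two components, and $N$ points everywhere into the same one,
which we call $W$. Let $\Sigma'$ be the set of points of $\Sigma$ at distance
greater than $2$ from $\partial B$. For $x\in\Sigma'$ we have
$$\mu(x)=\sup_{y\in\Sigma-\{x\}}k(x,y),\qquad
k(x,y)=\frac{2\la y-x,N(x)\ra}{|y-x|^2}.$$
As $\Sigma$ is embedded, $k$ extends continuously when the diagonal is
replaced by the unit tangent bundle, with value $\la Av,v\ra$ at a unit
vector $v$. Hence $\mu\geq\lambda_1>1$. Since $k(x,y)<1$ when $|y-x|>2$ and
$\Sigma$ is proper, $\mu$ is finite and continuous on $\Sigma'$. Where
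$\mu>\lambda_1$, the supremum is attained at some $y\neq x$.

A smooth function $\varphi$ {\it touches} a function $f$ from above at $x$
if $\varphi\geq f$ near $x$ and $\varphi(x)=f(x)$. An inequality
$\Delta f\geq F(x,f,\nabla f)$ holds {\it in the viscosity sense} if it holds
at $x$ for every $\varphi$ touching $f$ from above at $x$.

The next lemma is the Euclidean form of computations of
Brendle~\cite{Br1} and of Andrews and Li~\cite{AL}. We include the proof
because we need the exact gradient terms.

\begin{lemma}\label{twopoint}
Let $x\in\Sigma'$.
\begin{enumerate}
\item If $\mu(x)>\lambda_1(x)$ and $\varphi$ touches $\mu$ from above at
$x$, then at $x$
$$\Delta\varphi\geq2\mu^2-|A|^2\mu+
\sum_{i=1}^2\frac{2\varphi_i^2}{\mu-\lambda_i},
\qquad\text{where }\varphi_i=e_i(\varphi).$$
\item If $\mu(x)=\lambda_1(x)$, then $e_1(a)=0$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $y\neq x$ with $k(x,y)=\mu(x)$, and put $d=y-x$ and $\rho=|d|$. Thus
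$\la d,N\ra=\mu\rho^2/2$. The function
$$P(x',y')=\tfrac12\varphi(x')|y'-x'|^2-\la y'-x',N(x')\ra$$
has a local minimum, equal to zero, at $(x,y)$. The inscribed ball at $x$
lies in $W$ and is tangent to $\Sigma$ at $y$. So $N(y)$ points to its
center, that is, $N(y)=N-\mu d$. This is the reflection of $N$ in the plane
$d^\perp$. Hence the reflected vectors
$\wt e_i=e_i-2\la d,e_i\ra d/\rho^2$ form an orthonormal basis of
$T_y\Sigma$. We use normal coordinates $x_i$ and $y_i$ adapted to these two
bases.

The equation $\partial_{x_i}P=0$ gives
$\varphi_i=2(\mu-\lambda_i)\la d,e_i\ra/\rho^2$. Using this, $\Delta x=2N$
and $\Delta N=-|A|^2N$, we find
\begin{align*}
\Delta_xP&=\frac{\rho^2}2\Big(\Delta\varphi
-\sum_i\frac{2\varphi_i^2}{\mu-\lambda_i}+|A|^2\mu-2\mu^2\Big)+2\mu-2,\\
\Delta_yP&=2\mu+\la\mu d-N,2N(y)\ra=2\mu-2,\\
\partial_{x_i}\partial_{y_i}P&=
\la\varphi_id-(\mu-\lambda_i)e_i,\wt e_i\ra=-(\mu-\lambda_i).
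\end{align*}
Item {\it 1} now follows from
$\sum_i(\partial_{x_i}+\partial_{y_i})^2P\geq0$.

For item {\it 2}, let $z=x+N/\lambda_1$ and let $\gamma$ be the geodesic with
$\gamma'(0)=e_1$. The function $f(t)=|\gamma(t)-z|^2$ has a minimum at $0$
and $f''(0)=0$. Therefore
$0=f'''(0)=-\frac2{\lambda_1}\la(\nabla_{e_1}A)e_1,e_1\ra
=-\frac2{\lambda_1}e_1(a)$.
\end{proof}

\section{Proofs of the main theorems.}\label{sec4}

We keep the setting of Section~\ref{sec3}. On $\Sigma'$ define
$$\nu=\mu-1,\qquad w=\log\frac\nu a,\qquad
Y=e^w-1=\frac{\mu-\lambda_1}{a},\qquad U=Y^2,\qquad V=\frac U\mu .$$
These functions are continuous and nonnegative. Item {\it 3} of the next
proposition is the inequality announced in the introduction, because
$\Delta^*=a^{-2}\Delta$ by \eqref{parallel}.

\begin{proposition}\label{ineq}
The following inequalities hold in the viscosity sense.
\begin{enumerate}
\item $\Delta w\geq\big(e_1(w+\log a)\big)^2$ on $\Sigma'$.
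\item $\Delta U\geq4\nu U$ on the set where $\mu>\lambda_1$.
\item $\Delta V\geq2a^2(V+V^2)$ on the set where $\mu>\lambda_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a point where $w=0$, a function touching $w$ from above has a local
minimum. So item {\it 1} holds there by item {\it 2} of
Lemma~\ref{twopoint}.

Now consider a point where $\mu>\lambda_1$. Each of $w,U,V$ has the form
$F(x,\mu(x))$, where $F$ is smooth and $\partial F/\partial\mu>0$ for
$\mu>\lambda_1$. By the implicit function theorem, a function touching
$F(x,\mu)$ from above equals $F(x,\varphi)$ for some $\varphi$ touching $\mu$
from above. We may therefore compute as if $\mu$ were smooth and satisfied
the inequality of Lemma~\ref{twopoint}, which reads
$$\Delta\nu\geq2(1+\nu)(\nu-a^2)+\frac{2\nu_1^2}{\nu-a}
+\frac{2\nu_2^2}{\nu+a}.$$
Put $\ell=\log\nu$, $q=a/\nu$ and $s=\nu/\mu$, so that $0<q,s<1$. By
\eqref{simons} we have $\Delta\ell=\Delta w+2(1-a^2)$, and the last
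inequality becomes
\begin{equation}\label{w}
\Delta w\geq2\nu(1-q^2)+\frac{1+q}{1-q}\,\ell_1^2+\frac{1-q}{1+q}\,\ell_2^2 .
\end{equation}
Since $\ell=w+\log a$, this proves item {\it 1}. Next,
\begin{equation}\label{Y}
\Delta\log Y=\frac{\Delta w}{1-q}-q|\nabla\log Y|^2 .
\end{equation}
With \eqref{w} this gives $\Delta Y\geq2\nu Y$, and item {\it 2} follows.

For item {\it 3}, note that
$\Delta\log\mu=s\Delta\ell+s(1-s)|\nabla\ell|^2$. Together with \eqref{Y},
this gives
$$\Delta\log V=\Big(\frac2{1-q}-s\Big)\Delta w-2s(1-a^2)
-s(1-s)|\nabla\ell|^2-2q|\nabla\log Y|^2 .$$
By \eqref{w}, the first term on the right is at least
$$2\nu(1+q)\big(2-s(1-q)\big)+\Big(\frac{2(1-s)}{1+q}+s\Big)|\nabla\ell|^2
\;\geq\;2\nu(2-s)+|\nabla\ell|^2 .$$
Since $2\nabla\log Y=\nabla\log V+s\nabla\ell$, we also have
$$2q|\nabla\log Y|^2\leq|\nabla\log V|^2+s^2|\nabla\ell|^2 .$$
The total coefficient of $|\nabla\ell|^2$ is then
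$1-s(1-s)-s^2=1-s\geq0$. Using $s=\nu(1-s)$, we obtain
$$\frac{\Delta V}V=\Delta\log V+|\nabla\log V|^2
\geq2\nu(2-s)-2s+2sa^2=2(\nu+sa^2).$$
Finally, $\nu+sa^2-a^2(1+V)=\big(\nu+2a(\nu-a)\big)/\mu>0$.
\end{proof}

We next construct barriers. For $t>0$ let $h(t)=\sinh^{-2}(t/3)$. For an
open cube $C\subset\rth$ of side $2L$, let $t_1,\dots,t_6$ be the distances
to the planes of its faces, and define $b=\sum_jh(t_j)$ on $C$. Then $b$ is
positive, tends to infinity at $\partial C$, and equals $6h(L)$ at the center.

\begin{lemma}\label{barrier}
Wherever they are defined on $\Sigma$, the functions $b=b(x)$ and
$b^*=b(x^*)$ satisfy
$$\Delta b<2(b+b^2),\qquad\Delta b^*<2a^2\big(b^*+(b^*)^2\big).$$
\end{lemma}

\begin{proof}
We have $h''=\frac49h+\frac23h^2$ and
$|h'|=\frac23h\sqrt{1+h}\leq\frac23h+\frac13h^2$. Hence
$h''+2|h'|<2(h+h^2)$. Each $t_j$ is affine with unit gradient. So $t_j(x)$
has gradient at most $1$ and Laplacian at most $2$ in absolute value. By
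\eqref{parallel}, the corresponding bounds for $t_j(x^*)$ are $a$ and $2a^2$.
Now sum over $j$ and use $\sum_jh(t_j)^2\leq(\sum_jh(t_j))^2$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{pinch}.}
Let $L=(R-4)/4\geq6$ and $v=6h(L)$. Then $v\leq6/\sinh^22<\frac12$. We first
show that
\begin{equation}\label{Vbound}
V(x_0)\leq v\qquad\text{for all }x_0\in\Sigma\text{ with }|x_0-p|\leq2L .
\end{equation}
Let $C$ be a cube of side $2L$ centered at $x_0^*$. If $x\in\Sigma$ and
$x^*\in\overline C$, then
$$|x-p|\leq2L+2+\sqrt3L<R-2 .$$
Since $\Sigma$ is proper, these points $x$ form a compact subset of
$\Sigma'$. Suppose that $V-b^*$ is positive somewhere. As $b$ blows up at
$\partial C$, the function $V-b^*$ attains a positive maximum. At that point
$\mu>\lambda_1$, and Proposition~\ref{ineq} gives
$$\Delta b^*\geq2a^2(V+V^2)>2a^2\big(b^*+(b^*)^2\big),$$
contrary to Lemma~\ref{barrier}. Thus $V\leq b^*$, which proves
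\eqref{Vbound}.

The bound \eqref{Vbound} says little about $Y$ where $\mu$ is large, so we
apply the maximum principle again. Let $C$ now be a cube of side $2L$
centered at $p$. The function $U-b$ attains its maximum on $\Sigma\cap C$.
Suppose this maximum exceeds $2v$. At the maximum point,
$2v<U=\mu V\leq\mu v$. Hence $\nu>1$ and $U\leq2\nu v\leq\nu$. By
Proposition~\ref{ineq},
$$\Delta b\geq4\nu U\geq2(U+U^2)>2(b+b^2),$$
again contrary to Lemma~\ref{barrier}. Therefore $U(p)\leq2v+b(p)=3v$.

Since $\sinh t\geq0.49\,e^t$ for $t\geq2$, we conclude that
\begin{equation}\label{Ybound}
w(p)\leq Y(p)\leq\frac{\sqrt{18}}{\sinh(L/3)}\leq13\,e^{-R/12}.
\end{equation}
The theorem follows, because
$\mu-\lambda_1=\frac12(\lambda_1-\lambda_2)Y$. \qed

\vspace{.3cm}

\noindent{\bf Proof of Theorem~\ref{class}.}
Take $B=\rth$ and let $\Sigma$ be the given surface. The proof of
\eqref{Vbound} applies for every $L\geq6$, so $V\equiv0$. By item {\it 2} of
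Lemma~\ref{twopoint}, $e_1(a)\equiv0$. Thus a scaled chart of $\Sigma$ is the
restriction of a model with $\alpha,\beta>0$. By Lemma~\ref{model}, $\Sigma$
has an open set in common with an unduloid. Both surfaces are connected,
properly embedded and real analytic, so they are equal. \qed

\vspace{.3cm}

To prove Theorem~\ref{tube} we must turn the smallness of $w$ into
geometric control, without any curvature bound. This takes three lemmas.
We write $D_r$ for the disk of radius $r$ about the origin of $\R^2$.

\begin{lemma}\label{limit}
Let $(\hX_n,\ho_n)$ be scaled charts, defined on $D_r$, of surfaces
$\Sigma_n$ as in Section~\ref{sec3}. Suppose that $E_n\leq16$ and that
$w\to0$ uniformly on these charts. Then a subsequence converges smoothly on
compact subsets of $D_r$ to a model.
\end{lemma}

\begin{proof}
We have $\ho_n(0)=0$, $\alpha_n+\beta_n\leq1$, and the gradients of the
$\ho_n$ are bounded. By elliptic estimates and \eqref{system}, a subsequence
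converges smoothly on compact subsets to a solution $(\hX,\ho)$ of
\eqref{system} with $E(0)=1$. It remains to show that $\ho_1=0$.

Let $w_n$ be the function $w$ in the $n$-th chart. Item {\it 1} of
Proposition~\ref{ineq} is conformally invariant, so in the viscosity sense
$$(\partial_1^2+\partial_2^2)w_n\geq(\partial_1w_n-2\partial_1\ho_n)^2 .$$
Fix $u^0\in D_r$ and $\theta>0$. Since $w_n\to0$ uniformly, the function
$w_n-\theta|u-u^0|^2$ has a local maximum at points $u^n\to u^0$. There
$$4\theta\geq\big(2\theta(u^n_1-u^0_1)-2\partial_1\ho_n(u^n)\big)^2 .$$
In the limit, $\ho_1(u^0)^2\leq\theta$. Since $\theta$ is arbitrary,
$\ho_1(u^0)=0$.
\end{proof}

\begin{lemma}\label{gradient}
For every $\eta\in(0,\frac12]$ there is a $\delta>0$, independent of
$\Sigma$, with the following property. If $x\in\Sigma$,
$\dist(x,\partial B)>3$, and $w\leq\delta$ at all points of $\Sigma$ within
distance $1$ of $x$, then $|\nabla^0\tau|(x)\leq\eta$.
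\end{lemma}

\begin{proof}
Let $d$ be the intrinsic distance of $g$. Closed intrinsic balls about $x$
of radius at most $1$ are compact. Call a point $y$ with $d(x,y)\leq\frac12$
{\it controlled} if $\sigma\geq\sigma(y)/2$ on the intrinsic ball of radius
$\sigma(y)/4$ about $y$.

Suppose $y$ is controlled. By \eqref{scales}, on this ball we have
$w\leq\delta$ and $|\omega-\omega(y)|\leq\frac12$, and hence
$\tau\geq\tau(y)/4$. Also, a path from $y$ which leaves the ball has flat
length greater than $\tau(y)/8$. So the scaled chart at $y$ is defined on
$D_{1/8}$ and has $E\leq16$ there. Now $|\nabla^0\tau|(y)$ is the length of
the gradient of $E^{-1/2}$ at the origin, and $E$ is constant for a model.
By Lemma~\ref{limit}, we can choose $\delta$ so that
$|\nabla^0\tau|(y)\leq\eta$ at every controlled point. At such a point,
\begin{equation}\label{sigmagrad}
|\nabla\sigma|=|\tau\nabla^0\omega+\nabla^0\tau|\leq\tfrac32 .
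\end{equation}

It remains to show that $x$ is controlled. Since $0<\sigma\leq1$, the
function $\sigma+2d(x,\cdot)$ attains its minimum on $\Sigma$ at a point $y$
with $d(x,y)\leq\frac12$. By the triangle inequality,
$\sigma\geq\sigma(y)-2d(y,\cdot)$, so $y$ is controlled. If $y\neq x$, then
$\sigma\geq\sigma(y)+2d(y,\cdot)$ along a minimizing geodesic from $y$ to
$x$. This contradicts \eqref{sigmagrad}. Hence $y=x$.
\end{proof}

\begin{lemma}\label{neck}
For every $\ve\in(0,\frac1{100}]$ there is an $R_\ve$, independent of
$\Sigma$, such that the following holds at every $x\in\Sigma$ with
$\dist(x,\partial B)\geq R_\ve$.
\begin{enumerate}
\item The scaled chart at $x$ is defined on $\overline D_{1/\ve}$. It is
$\ve$-close in $C^2$ there to a model with the same $\alpha$ and $\beta$.
\item The point $x$ lies on a simple closed geodesic $\gamma_x$ of $g_0$, of
flat length less than $7\tau(x)$. This geodesic is the central circle of an
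embedded flat product cylinder $C_x\subset\Sigma$ of height $40\tau(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any sequence $x_n\in\Sigma_n\subset B_n$ with
$\dist(x_n,\partial B_n)\to\infty$. It suffices to prove both items for large
$n$ in a subsequence. By \eqref{Ybound} and Lemma~\ref{gradient}, $w$ and
$|\nabla^0\tau|$ tend to zero uniformly within any fixed distance of $x_n$.

Fix $T>0$ and follow a flat geodesic from $x_n$ for flat length at most
$T\tau(x_n)$. As long as $\tau\geq\tau(x_n)/2$, we have
$e^\omega\leq1/\tau\leq2/\tau(x_n)$. So the geodesic stays in the compact
part of $\Sigma_n$ within distance $2T$ of $x_n$, and $\tau$ changes along it
by only $o(\tau(x_n))$. By continuity, for large $n$ the geodesic exists
for the full length.

Thus the scaled charts $\hX_n$ at $x_n$ are defined on disks which exhaust
$\R^2$, and $E_n\to1$ on compact sets. By Lemma~\ref{limit}, a subsequence
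converges smoothly on compact sets to a model $\hX$. Consider the models
with constants $\alpha_n,\beta_n$, with the frame of $\hX_n$ at the origin,
and with $\ho'(0)=\pm(1-(\alpha_n+\beta_n)^2)^{1/2}$. For the right choice of
sign they also converge to $\hX$. This proves item {\it 1}.

We next show that $\hX_n$ closes up. The limit $\hX$ is $2\pi$-periodic in
$u_1$ and is transverse to its normal line at the origin. So there are
$v_n\to(2\pi,0)$ and $t_n\to0$ with $\hX_n(v_n)=t_nN(x_n)$. Let
$x_n'\in\Sigma_n$ be the point with coordinate $v_n$. Then
$N(x_n')-N(x_n)\to0$ and $\sigma(x_n')/\sigma(x_n)\to1$. For large $n$,
\eqref{scales} gives at both points
$$\mu=1+ae^w\leq2\lambda_1\leq2/\sigma .$$
If $t_n>0$, then $\sigma(x_n)\,k(x_n,x_n')=2/t_n$. If $t_n<0$, then
$\sigma(x_n)\,k(x_n',x_n)=(2+o(1))/|t_n|$. For large $n$ both contradict the
bound on $\mu$. Hence $t_n=0$, and $x_n'=x_n$ because $\Sigma_n$ is embedded.

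Near the origin, $\hX_n(u+v_n)$ and $\hX_n(u)$ are therefore scaled charts at
the same point. They can differ only by changes of sign of $u_1$ and $u_2$.
Their differentials at the origin have the same limit, so for large $n$
they agree near the origin. Being local isometries for a multiple of
$g_0$, they agree wherever both are defined.

So $\hX_n$ descends to the flat cylinder
$\{u:\dist(u,\R v_n)\leq20\}/\Z v_n$. After linear changes of variables
tending to the identity, these maps converge in $C^1$ to $\hX$ on
$(\R/2\pi\Z)\times[-20,20]$. This limit is an embedding by
Lemma~\ref{model}, so the maps are embeddings for large $n$. Since
$|v_n|\to2\pi<7$, item {\it 2} follows.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{tube}.}
For $x\in G$, apply Lemma~\ref{neck} to the component containing $x$ of the
intersection of $M$ with the open ball of radius $R_\ve$ about $x$. Item
{\it 2} of the theorem follows from item {\it 1} of that lemma and from
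Lemma~\ref{model}, with $r=\sigma(x)=\alpha$.

Let $T=\bigcup_{x\in G}\gamma_x$. This set contains $G$ and contains no
umbilics. Suppose $\gamma_x$ meets $\gamma_y$, with $\tau(y)\leq\tau(x)$. Then
$\gamma_y$ has flat length less than $7\tau(x)$, so it lies in $C_x$. The only
simple closed geodesics in $C_x$ are its parallels. Hence
$\gamma_y=\gamma_x$.

The set $G$ is open, and the same argument shows that $\gamma_y$ is a
parallel of $C_x$ for all $y$ near $x$. So $T$ is open, and the curves
$\gamma_x$ are the fibers of a locally trivial circle bundle
$\pi\colon T\to\Lambda$ over a one-manifold. The base is Hausdorff because
the fibers are compact. If $\Lambda$ had a circle component, then $M$ would
be a closed surface without umbilics, contrary to Theorem~\ref{class}. Thus
the components of $\Lambda$ are intervals, and those of $T$ are open
annuli. \qed

\vspace{.3cm}

\noindent{\bf Proof of Theorem~\ref{index}.}
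Fix $\ve=\frac1{100}$, and let $G$ and $\pi\colon T\to\Lambda$ be as above.
Suppose that $B_0$ is a closed ball such that $S=M\cap\partial B_0$ lies in
$G$. Choose a finite union $J\subset\Lambda$ of disjoint compact intervals
whose interior contains the compact set $\pi(S)$, and define
$$\Omega=(M\cap B_0)\cup\pi^{-1}(J).$$
A fiber which does not lie over the interior of $J$ misses $S$, so it is
either inside $B_0$ or outside $B_0$. It follows that $\Omega$ is a compact
surface, whose boundary consists of the fibers over $\partial J$ that lie
outside $B_0$. These are geodesics of $g_0$. The Gauss--Bonnet formula for
the cone metric $g_0$ therefore gives, for each component $\Omega'$ of
$\Omega$,
\begin{equation}\label{count}
\text{number of umbilics in }\Omega'=-2\chi(\Omega').
\end{equation}
All umbilics of $\Omega$ lie in $B_0$.

We first prove item {\it 1}. Suppose $M$ has finitely many umbilics. Choose
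$B_0$ so large that it meets $M$ and that every point of $M$ outside its
interior lies in $G$. The closure of $M-\Omega$ is then
$\pi^{-1}(\Lambda')$, where $\Lambda'\subset\Lambda$ is a one-manifold with
finitely many boundary points. Since $M$ is connected, every component of
$\Lambda'$ has a boundary point. So $M$ is obtained from $\Omega$ by attaching
finitely many compact or half-open annuli along boundary circles. Hence
$M$ has finite topology and $\chi(M)=\chi(\Omega)$, and \eqref{count} gives
the number of umbilics.

Conversely, suppose $M$ has finite topology. By the theorem of Korevaar,
Kusner and Solomon~\cite{KKS}, each annular end of a properly embedded $CMC$
surface is smoothly asymptotic to an unduloid. On an unduloid, $a$ is
bounded away from zero. So the umbilics of $M$ lie in a compact set, and
since they are isolated, there are finitely many.

For item {\it 2}, let $c=2R_\ve+2$. The region between the spheres of radii
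$R$ and $R+c(n+1)$ contains $n+1$ disjoint open shells of width $c$. One of
them contains no umbilic. Let $B_0$ be the ball bounded by the middle sphere
of that shell. Then $S\subset G$, and $\Omega$ contains $M\cap\B(R)$ and at
most $n$ umbilics. Every component of $\Omega$ has nonempty boundary,
because $M$ is connected and noncompact. By \eqref{count}, a component of
genus $\mathrm{g}\geq1$ contains at least $4\mathrm{g}-2\geq2\mathrm{g}$
umbilics. So the total genus of $\Omega$ is at most $n/2$. \qed

\begin{remark}
Embeddedness cannot be dropped from Theorem~\ref{class}. The nodoids and the
tori of Wente~\cite{We} are properly immersed and have no umbilics.
Properness was used to define the mean convex side $W$ and to obtain
compactness in the maximum principle. We make no claim about complete
embedded surfaces which are not proper.
\end{remark}

\begin{remark}
Lemma~\ref{neck} is local, so it also applies to a properly embedded $CMC$
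surface with compact boundary, at points far from the boundary and from the
umbilics. The proof of Theorem~\ref{index} then shows that an end which has
a representative with finitely many umbilics is annular. By~\cite{KKS}, such
an end is asymptotic to an unduloid.
\end{remark}

\begin{remark}\label{minimal}
For general $H>0$, item {\it 3} of Proposition~\ref{ineq} reads
$\Delta V\geq2a^2(V+HV^2)$. As $H\to0$ the quadratic term disappears, and
the proper map $Hx^*=Hx+N$ degenerates to the Gauss map. This is where our
argument stops for minimal surfaces. The helicoid and Scherk's surfaces show
that its conclusion fails for them as well.
\end{remark}

\end{document}
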